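\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\Y}{\mathcal Y}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{From duality to multi-point distributions for ASEP and the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Borodin, Corwin and Sasamoto expressed the $\tau$-Laplace transform of the
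ASEP current at one site, for step and step Bernoulli initial data, as a
Fredholm determinant. We extend their formula to any number of sites and to
any deterministic initial configuration that is empty far to the left and
full far to the right. The result is a Fredholm-type series with cross terms.
We prove that it converges for every asymmetry $\tau\in(0,1)$, by an estimate
that is uniform as $\tau\to1$.

This has two consequences. The first is a convergent exact formula for the
joint Laplace transform of the narrow wedge solution of the KPZ equation, at
any time and any finite set of spatial points. The second is that the
finite-dimensional distributions of step ASEP approach those of the Airy
process at the optimal rate $t^{-1/3}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of what is known about fluctuations in the Kardar--Parisi--Zhang (KPZ)
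class was first read off from exact formulas. For determinantal models such as
TASEP, these describe the whole law of the system at a fixed time, from any
initial data \cite{MQR}. For the asymmetric simple exclusion process (ASEP) and
the KPZ equation, the formulas that have proved tractable describe a single
point. This article extends them to any number of points.

In ASEP, particles on $\Z$ jump right at rate $p$ and left at rate $q$, and
jumps onto occupied sites are suppressed. We assume $0<p<q$ and $p+q=1$, and set
\[
\tau=p/q,\qquad \gamma=q-p,\qquad \epsilon=-\log\tau .
\]
Let $N_x(t)$ be the number of particles in $(-\infty,x]$ at time $t$. Step
initial data means that the occupied set is $\Z_{>0}$. For such data, Borodin,
Corwin and Sasamoto \cite[Theorem 1.3]{BCS} used duality to write
$\E[1/(-\zeta\tau^{N_x(t)};\tau)_\infty]$ as a Fredholm determinant.

The following series takes the place of that determinant for $m$ sites. Put
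$d_m=1/(8m^2(m+1)^2)$, choose $0<\delta\le d_m\min(\epsilon,1)$, and let
$R_j=e^{\delta(2j-m-2)/m}$, so that $e^{-\delta}=R_1<\dots<R_{m+1}=e^{\delta}$.
Let $g_1,\dots,g_m$ be functions such that $g_i/g_j$ is a polynomial for $i<j$.
Define complex measures $\nu_{ij}$ by
\begin{equation}\label{nu}
\int h\,d\nu_{ij}=\oint\limits_{|w|=e^{\delta}}\ \oint\limits_{|v|=e^{-\delta}}
\frac{h(w,v)}{1-v/w}\,\frac{g_i(w)}{g_j(v)}\,
\frac{dv}{2\pi\iota v}\frac{dw}{2\pi\iota w}
-\mathbf 1_{i<j}\oint\limits_{|z|=R_j}h(z,z)\,\frac{g_i(z)}{g_j(z)}\,
\frac{dz}{2\pi\iota z}.
\end{equation}
Set
\[
S_\zeta(y)=\sum_{n\in\Z}\frac{\zeta\tau^n}{1+\zeta\tau^n}\,y^n
\quad(1<|y|<\tau^{-1}),\qquad
\Xi(w,v;w',v')=\frac{(\tau w/w';\tau)_\infty(\tau v/v';\tau)_\infty}
{(\tau w/v';\tau)_\infty(\tau v/w';\tau)_\infty}.
\]
For $\vec\ell\in\Z_{\ge0}^m$ with sum $\ell$, split $\{1,\dots,\ell\}$ into
consecutive groups of sizes $\ell_1,\dots,\ell_m$, and write $[a]$ for the
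number of the group containing $a$. Define
\begin{equation}\label{D}
\begin{split}
\D(g_1,\dots,g_m;\vec\zeta\,)=\sum_{\vec\ell}
\frac{(-1)^\ell}{\ell_1!\cdots\ell_m!}\sum_{\sigma\in\mathfrak S_\ell}\sgn(\sigma)
\int&\prod_{[a]<[b]}\Xi(w_a,v_a;w_b,v_b)\\
&\times\prod_{a=1}^\ell S_{\zeta_{[a]}}(w_a/v_a)\,
\nu_{[a],[\sigma a]}(dw_a,dv_{\sigma a}).
\end{split}
\end{equation}
Without the cross terms $\Xi$, this would be the expansion of $\det(I-K)$ on
$\ell^2(\{1,\dots,m\}\times\Z)$ for the extended kernel
$K(i,n;j,n')=\frac{\zeta_i\tau^n}{1+\zeta_i\tau^n}\int w^nv^{-n'}d\nu_{ij}$.

\begin{theorem}\label{main}
Let $\tau\in(0,1)$. Start ASEP from the occupied set $Y\cup\Z_{>0}$, where
$Y=\{y_1<\dots<y_r\}$ is any finite subset of $\Z_{\le0}$. Let
$\xi(z)=(1+\tau z)/(1+z)$ and
\[
g_x(z)=\frac{e^{\gamma t/(1+z)}}{(1+z)^{x}\prod_{b=1}^r(z-u_b)},\qquad
\omega_Y(du)=\prod_{a<b}\frac{u_a-u_b}{\tau u_a-u_b}
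\prod_{b=1}^r\frac{-\xi(u_b)^{-y_b}\,du_b}{2\pi\iota\,u_b(1+u_b)},
\]
where the $u_b$ run over a small circle around $-1$. Then for all $t\ge0$,
$m\ge1$, integers $x_1\le\dots\le x_m$ and $\zeta_i\in\C\setminus(-\infty,0]$,
\begin{equation}\label{maineq}
\E\Bigl[\prod_{i=1}^m\frac1{(-\zeta_i\tau^{N_{x_i}(t)};\tau)_\infty}\Bigr]
=\int\D(g_{x_1},\dots,g_{x_m};\vec\zeta\,)\,\omega_Y(du).
\end{equation}
The sum over $\vec\ell$ converges absolutely and uniformly in $u$. For step
initial data, $r=0$ and there is no $u$ integral.
\end{theorem}

The left side determines the joint law of the $N_{x_i}(t)$. For $m=1$ and
$r=0$ there are no cross terms, and we recover the determinant of \cite{BCS},
in the form given to it by Borodin and Olshanski \cite{BO}. Up to translation,
the theorem covers every configuration that is empty far to the left and full
far to the right. For any other configuration with a left-most particle, fill
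all sites beyond $L$ and let $L\to\infty$ in the formula. The limit is the
desired transform, because no influence crosses a bond whose clocks have not
rung by time $t$.

Several formulas beyond the one-point step case were known. Tracy and Widom
treated one particle with general initial data \cite{TW1} and gave integral
formulas for joint probabilities \cite{TW3}, and \cite{OQR} treats one point
with half-flat data. Joint moments appear in \cite{BCS,BCPS,BP}. The closest
earlier work is Dimitrov's \cite{Dim}. It contains a series with the same cross
terms for the stochastic six-vertex model, at two points and for sufficiently
small parameters. The restriction arises because the cross terms can be as
large as $e^{c\ell_1\ell_2}$, which the factorials cannot absorb. For the same
reason, the two-point asymptotics of Nguyen and Zygouras \cite{NZ} for the
log-gamma polymer are conditional. Extensions to all parameters, to more points,
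to ASEP and to the KPZ equation are named as goals in \cite[Section 1]{Dim}.

We control the cross terms as follows. After antisymmetrization, the factors
$S_\zeta$ of each group form an elliptic Cauchy determinant, which Frobenius'
identity evaluates. This supplies cross terms \emph{inside} each group. Together
with those between groups, they form the exponential of a quadratic form whose
real part has the favorable sign when the variables lie on the unit circle.
Frobenius' identity was used earlier for the periodic Schur process \cite{Bor}
and for one-point formulas of $q$-TASEP \cite{IS}.

The resulting estimate survives the weakly asymmetric limit. Let $Z$ solve the
stochastic heat equation $\partial_TZ=\frac12\partial_X^2Z+Z\dot{\mathcal W}$
with space-time white noise $\dot{\mathcal W}$ and $Z(0,\cdot)=\delta_0$. Then
$\log Z$ is the narrow wedge solution of the KPZ equation. Fix $T>0$ and put
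$\Y(X)=e^{T/24+X^2/(2T)}Z(T,X)$.

\begin{theorem}\label{kpz}
Let $T>0$, $X_1<\dots<X_m$ and $s_1,\dots,s_m>0$. Write
$\Delta_{ab}=(X_{[b]}-X_{[a]})/T$. Then
\begin{equation}\label{kpzeq}
\begin{split}
\E\bigl[e^{-\sum_is_i\Y(X_i)}\bigr]=\sum_{\vec\ell}
\frac{(-1)^\ell}{\ell_1!\cdots\ell_m!}\int
\prod_{[a]<[b]}\frac{\Gamma(\Delta_{ab}+V_b-W_a)\,\Gamma(\Delta_{ab}+W_b-V_a)}
{\Gamma(\Delta_{ab}+W_b-W_a)\,\Gamma(\Delta_{ab}+V_b-V_a)}&\\
\times\prod_{i=1}^m\det\Bigl[\frac1{W_a-V_b}\Bigr]_{[a]=[b]=i}\
\prod_{a=1}^\ell\frac{\pi s_{[a]}^{W_a-V_a}e^{T(W_a^3-V_a^3)/6}}
{\sin\pi(W_a-V_a)}\,\frac{dW_a\,dV_a}{(2\pi\iota)^2}&.
\end{split}
\end{equation}
Here $W_a\in d+\iota\R$ and $V_a\in-d+\iota\R$, where $0<d\le d_m$ and
$2dT<X_{i+1}-X_i$ for all $i$. The series converges absolutely.
\end{theorem}

The case $m=1$ is the formula of \cite{ACQ,SS}. For $m=2$, series with Gamma
function cross terms were obtained by the nonrigorous replica method in
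\cite{PS,Dot,ISS}. We know of no earlier proof of such a formula for $m\ge2$.

The series is also suited to long-time asymptotics. Let $\mathcal A$ be the
Airy process \cite{PrSp}.

\begin{theorem}\label{airy}
Fix $\tau\in(0,1)$, $\alpha_1<\dots<\alpha_m$ and $b_0>0$, and let
$x_i=\lfloor2^{1/3}\alpha_it^{2/3}\rfloor$. For step initial data there is $C$
such that, for all $t\ge1$ and $|b_i|\le b_0$,
\[
\Bigl|\PP\Bigl(N_{x_i}(t/\gamma)\ge\frac t4+\frac{x_i}2
+\frac{\alpha_i^2-b_i}{2^{4/3}}\,t^{1/3}\ \ \forall i\Bigr)
-\PP\bigl(\mathcal A(\alpha_i)\le b_i\ \ \forall i\bigr)\Bigr|\le Ct^{-1/3}.
\]
\end{theorem}

Convergence without a rate was proved in \cite{TW2} for $m=1$, and in
\cite{QS,ACH} for all $m$ by other methods. The order $t^{-1/3}$ cannot be
improved, since the first probability is constant in each $b_i$ on intervals
of length $2^{4/3}t^{-1/3}$. All our results concern a single time. We carry
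out asymptotics only for step data and near the origin.

\subsection{Outline}
Section \ref{sec2} computes joint moments for general initial data. Section
\ref{sec3} bounds the cross terms, sums the moments and proves Theorem
\ref{main}. Theorem \ref{airy} is proved in Section \ref{sec4} and Theorem
\ref{kpz} in Section \ref{sec5}. Appendix \ref{app} contains the algebraic
identities we use.

\subsection{Notations}
We write $\iota=\sqrt{-1}$ and $(a;\tau)_n=\prod_{0\le j<n}(1-a\tau^j)$. Circles
are oriented counterclockwise and vertical lines upward. Constants $c,C>0$ may
change from line to line, but never depend on $\vec\ell$.

\section{Duality and nested contour integrals for general initial data}
\label{sec2}

\subsection{Contours}
We use the contours of \cite{BCS}, rescaled by $\tau^{-1}$.

\begin{definition}
Let $\mathsf c(z,z')=(z'-z)/(z'-z/\tau)$. Let $C_{-1}$ be a circle around $-1$
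of radius less than $1-e^{-\delta}$, so small that $|\mathsf c(z,z')|\le1$ for
$z,z'$ on or inside it. For $f_1,\dots,f_k$ holomorphic near $C_{-1}$ and near
$0$, with $f_A(0)=1$, set
\[
M(f_1,\dots,f_k)=\oint\cdots\oint\prod_{A<B}\mathsf c(z_A,z_B)
\prod_{A=1}^kf_A(z_A)\frac{dz_A}{2\pi\iota z_A}.
\]
The $z_A$ contour is the union of $C_{-1}$ and a tiny circle $|z|=\varrho_A$,
where $\varrho_A<\tau\varrho_{A+1}$.
\end{definition}

Shrinking the tiny circles to $0$, in increasing order of index, gives
\begin{equation}\label{subset}
M(f_1,\dots,f_k)=\sum_{I\subset\{1,\dots,k\}}\tau^{e(I)}
\oint_{C_{-1}^{I}}\prod_{A<B\in I}\mathsf c(z_A,z_B)
\prod_{A\in I}f_A(z_A)\frac{dz_A}{2\pi\iota z_A},
\end{equation}
where $e(I)$ counts the pairs $A<B$ with $A\in I$ and $B\notin I$. In particular,
\begin{equation}\label{Mbound}
|M(f_1,\dots,f_k)|\le\prod_A\Bigl(1+\max_{C_{-1}}|f_A|\Bigr).
\end{equation}

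\begin{lemma}\label{expand}
Let $2/\tau<L_1$, $L_A<\tau L_{A+1}$ and $1\le j\le k$. Suppose that the $f_A$
are rational. For each $B\ge j$, suppose that all poles of $f_B$ in
$|z|\le L_k$ lie inside $C_{-1}$, and that $f_A(z)f_B(z/\tau)$ has no pole
inside $C_{-1}$ when $A<B$. Then for $B\ge j$ the $z_B$ contour may be replaced
by $|z_B|=L_B$.
\end{lemma}

\begin{proof}
Expand the contours in the order $B=k,k-1,\dots,j$. The only poles crossed are
$z_B=z_A/\tau$ with $A<B$ and $z_A\in C_{-1}$. Regard the residue as a function
of $z_A$ inside $C_{-1}$. For $A'<B$ with $A'\ne A$, the pole of
$\mathsf c(z_{A'},z_A/\tau)$ at $z_A=z_{A'}$ is canceled by the numerator of the
factor joining $z_A$ and $z_{A'}$. By hypothesis there are no other poles, so
the $z_A$ integral of the residue vanishes.
\end{proof}

\subsection{Joint moments}
For $g_x$ as in Theorem \ref{main}, let
\[
f_x(z)=\frac{g_x(z)}{g_x(\tau z)}
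=e^{t(p/\xi(z)+q\xi(z)-1)}\,\xi(z)^x\prod_{b=1}^r\frac{\tau z-u_b}{z-u_b}.
\]
The $u$ circle lies inside $C_{-1}$. For step data, the next formula is in
\cite{BCS} when the $x_A$ coincide and in \cite{BP} in general.

\begin{proposition}\label{moments}
In the setting of Theorem \ref{main}, for all $x_1\le\dots\le x_k$,
\[
\E\Bigl[\prod_{A=1}^k\tau^{N_{x_A}(t)}\Bigr]
=\int M(f_{x_1},\dots,f_{x_k})\,\omega_Y(du).
\]
\end{proposition}

\begin{proof}
Denote the right side by $U(t;\vec x)$, for any $\vec x\in\Z^k$.

\emph{Step 1: evolution.} The form of $f_x$ gives
\begin{equation}\label{free}
\partial_tU(t;\vec x)=\sum_A\bigl[pU(t;\vec x-e_A)+qU(t;\vec x+e_A)-U(t;\vec x)\bigr].
\end{equation}
In any two adjacent coordinates $A$ and $A+1$ we also have
\begin{equation}\label{bc}
pU(\dots,x,x,\dots)+qU(\dots,x+1,x+1,\dots)-U(\dots,x,x+1,\dots)=0.
\end{equation}
Indeed, $p+q\xi(z)\xi(z')-\xi(z')=-\gamma(z-\tau z')/((1+z)(1+z'))$ cancels the
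pole of $\mathsf c(z_A,z_{A+1})$. The two contours can then be made equal, and
the integrand is antisymmetric.

Define a linear functional $\U_t$ on polynomials in commuting symbols $Q_x$,
$x\in\Z$, by $\U_t(Q_{x_1}\cdots Q_{x_k})=U(t;\vec x)$ for
$x_1\le\dots\le x_k$. By \eqref{bc}, it vanishes on the ideal generated by
\begin{equation}\label{quad}
(Q_{x+1}-Q_x)(Q_{x+1}-\tau Q_x),\qquad x\in\Z.
\end{equation}
So does the functional $\E_t$ that substitutes $Q_x=\tau^{N_x(t)}$ and takes
the expectation. We must show that $\U_t=\E_t$.

\emph{Step 2: initial data.} Let $t=0$, and set $y_1=1$ if $r=0$. If $x_k\ge0$,
Lemma \ref{expand} with $j=k$ lets us send $z_k$ to infinity. This replaces
$Q_{x_k}$ by $f_{x_k}(\infty)=\tau^{x_k+r}$.

If $x_1<y_1$, the terms of \eqref{subset} with $1\in I$ vanish after the $u$
integration. To see this, evaluate the $z_1$ integral by its residues at
$z_1=u_a$. The poles at $u_a=u_b$ are canceled by $\omega_Y$, and
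$\xi(u_a)^{x_1-y_a}/(1+u_a)$ is regular at $-1$. So the $u_a$ integral is zero.
The remaining terms of \eqref{subset} replace $Q_{x_1}$ by $1$.

Thus $\U_0$ factors through the quotient by \eqref{quad} and by the relations
$Q_x=1$ for $x<y_1$ and $Q_x=\tau^{x+r}$ for $x\ge0$. Each relation \eqref{quad}
has two distinct roots in $Q_{x+1}$. The quotient is therefore the algebra of
functions on the configurations $X\cup\Z_{>0}$ with
$X=\{x_1<\dots<x_r\}\subset[y_1,0]$. In this algebra the indicator of $X$ is
\[
\mathbf 1_X=\tau^{-r(r-1)/2}\prod_{A=1}^r\frac{Q_{x_A}-Q_{x_A-1}}{\tau-1}.
\]
In $\U_0(\mathbf 1_X)$, each $\xi(z_A)^{x_A}dz_A/z_A$ becomes
$\xi(z_A)^{x_A-1}dz_A/(1+z_A)$, which is regular at $0$ and at $-1$. Take the
residues at $z_A=u_{\sigma A}$ in turn, using
$\mathsf c(u,z)(\tau z-u)/(z-u)=\tau$, and change variables to
$\xi_b=\xi(u_b)$. We obtain
\[
\U_0(\mathbf 1_X)=\sum_{\sigma\in\mathfrak S_r}\oint\cdots\oint
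\prod_{\substack{A<B\\ \sigma A>\sigma B}}
\Bigl(-\frac{p+q\xi_{\sigma A}\xi_{\sigma B}-\xi_{\sigma A}}
{p+q\xi_{\sigma A}\xi_{\sigma B}-\xi_{\sigma B}}\Bigr)
\prod_A\xi_{\sigma A}^{\,x_A-y_{\sigma A}-1}\frac{d\xi_A}{2\pi\iota},
\]
with integrals over large circles. By \cite[Theorem 2.1 and the remark after its
proof]{TW1}, this is the $r$-particle transition probability from $Y$ to $X$ at
time $0$, namely $\mathbf 1_{X=Y}$. Hence $\U_0=\E_0$.

\emph{Step 3: distinct sites.} The duality result
\cite[Proposition 4.11(B)]{BCS} concerns a solution of \eqref{free} and
\eqref{bc} that grows at most exponentially in $\vec x$, uniformly for small
$t$. It states that if such a solution equals $\E_t(Q_{x_1}\cdots Q_{x_k})$ for
$x_1<\dots<x_k$ at $t=0$, then it does so for all $t$. The growth condition
holds by \eqref{Mbound}. So $\U_t=\E_t$ on square-free monomials.

\emph{Step 4: repeated sites.} We use induction on the degree $k$. Fix $\bar x$
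and $K>3^k$. For $x_1\le\dots\le x_k\le\bar x$ and $x_1\le0$ we claim that
\begin{equation}\label{far}
|(\U_t-\E_t)(Q_{x_1}\cdots Q_{x_k})|\le CK^{x_1}.
\end{equation}
By the induction hypothesis, it suffices to bound the effect of replacing
$Q_{x_1}$ by $1$. For $\E_t$ this is at most $\PP(N_{x_1}(t)>0)$, which has a
Poisson tail. For $\U_t$ it consists of the terms of \eqref{subset} with
$1\in I$, and we may shrink $C_{-1}$ and the $u$ circle until $|\xi|\ge K$ on
$C_{-1}$. This proves \eqref{far}.

Now take a monomial of degree $k$ and repeatedly rewrite a square by
$Q_{x+1}^2=(1+\tau)Q_xQ_{x+1}-\tau Q_x^2$. Each rewriting lowers the sum of the
indices. After $n$ rounds, the monomials that are not square-free have
coefficients of total absolute value at most $3^n$, and each has
$x_1\le\bar x-n/k$. Their contribution to $\U_t-\E_t$ tends to $0$ by
\eqref{far}.
\end{proof}

\section{A general scheme from nested contour integrals to multi-point series}
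\label{sec3}

\subsection{Control of the cross terms}
To group $i$ we attach
\[
\rho_{i,k}=\sum_{[a]=i}(w_a^k-v_a^k),\qquad
\Pi_i=\prod_{[a]=i}\frac{v_a}{w_a},\qquad
\mathsf C_i=\det\Bigl[\frac1{1-v_b/w_a}\Bigr]_{[a]=[b]=i}.
\]
Let $\beta_k=\tau^k/(k(1-\tau^k))$, so that
$\log\Xi(w,v;w',v')=-\sum_{k\ge1}\beta_k(w^k-v^k)(w'^{-k}-v'^{-k})$.

The measure $\sum_\sigma\sgn(\sigma)\prod_a\nu_{[a],[\sigma a]}$ is
antisymmetric in the $v_a$ of each group. Hence the term of \eqref{D} indexed
by $\vec\ell$ equals
\begin{equation}\label{sym}
\frac{(-1)^\ell}{(\ell_1!\cdots\ell_m!)^2}\sum_\sigma\sgn(\sigma)\int
\mathcal I\,\prod_a\nu_{[a],[\sigma a]}(dw_a,dv_{\sigma a}),
\end{equation}
where
\[
\mathcal I=\prod_i\det\bigl[S_{\zeta_i}(w_a/v_b)\bigr]_{[a]=[b]=i}
\prod_{[a]<[b]}\Xi(w_a,v_a;w_b,v_b).
\]
Let $\theta(y)=(y;\tau)_\infty(\tau/y;\tau)_\infty$. Frobenius' identity
\eqref{frob} gives
\begin{equation}\label{prod}
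\mathcal I=e^{-\mathcal E}\prod_i
\frac{\theta(-\Pi_i/\zeta_i)}{\theta(-1/\zeta_i)}\,\mathsf C_i,\qquad
\mathcal E=\sum_{k\ge1}\beta_k\sum_{i\le j}\rho_{i,k}\,\rho_{j,-k}.
\end{equation}
The terms with $i=j$ are what we have gained. On the support of the measure in
\eqref{sym},
\begin{equation}\label{adm}
|v_a|\in\{R_1,\dots,R_{[a]}\},\qquad|w_a|\in\{R_{[a]+1},\dots,R_{m+1}\}.
\end{equation}

\begin{lemma}\label{key}
There is $C$, depending only on $m$, such that under \eqref{adm}
\[
\max(1,|e^{-\mathcal E}|)\prod_{i=1}^me^{(\log|\Pi_i|)^2/\epsilon}\,|\mathsf C_i|
\le(C/\delta)^\ell .
\]
\end{lemma}

\begin{proof}
A \emph{layer} $\Lambda$ consists of the variables of one group on one circle.
There are $L=m(m+1)$ layers, some possibly empty. Write $\hat z=z/|z|$ and
\[
p_k(\Lambda)=\sum_{z\in\Lambda}\hat z^k,\qquad
\mathcal H=\delta\sum_\Lambda\sum_{k\ge0}e^{-4k\delta}|p_k(\Lambda)|^2 .
\]
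Note that $p_0(\Lambda)=|\Lambda|$. We bound each factor in terms of
$\mathcal H$.

Let $\hat\rho_{i,k}$ be $\rho_{i,k}$ with every variable $z$ replaced by
$\hat z$. Then $\hat\rho_{i,-k}=\overline{\hat\rho_{i,k}}$, so
\[
\Re\sum_{i\le j}\hat\rho_{i,k}\hat\rho_{j,-k}
=\frac12\sum_i|\hat\rho_{i,k}|^2+\frac12\Bigl|\sum_i\hat\rho_{i,k}\Bigr|^2 .
\]
Moreover $\sum_i|\rho_{i,\pm k}-\hat\rho_{i,\pm k}|\le E_k$, where
$E_k=k\delta e^{k\delta}\sum_\Lambda|p_k(\Lambda)|$. Therefore
\[
-\Re\sum_{i\le j}\rho_{i,k}\rho_{j,-k}
\le\sum_i\Bigl(-\frac12|\hat\rho_{i,k}|^2+2E_k|\hat\rho_{i,k}|\Bigr)+E_k^2
\le(2m+1)E_k^2 .
\]
We have $k^2\beta_k\le e^{-k\epsilon/2}/\epsilon$ and $12\delta\le\epsilon$, and
also $\sum_i|\log|\Pi_i||\le\delta\sum_\Lambda|\Lambda|$. By Cauchy--Schwarz over
the layers,
\begin{equation}\label{loss}
\max(0,-\Re\mathcal E)+\sum_i\frac{(\log|\Pi_i|)^2}{\epsilon}
\le(2m+2)L\,\frac\delta\epsilon\,\mathcal H\le\frac{\mathcal H}{4m}.
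\end{equation}

It remains to recover this loss from the Cauchy determinants. In group $i$, put
$R=\sqrt{R_iR_{i+1}}$. Then $1/(1-v/w)=\sum_{n\ge0}(v/R)^n(R/w)^n$ is an inner
product in $\ell^2$. By Cauchy--Schwarz in the exterior power,
$|\mathsf C_i|^2$ is at most the product of the two Gram determinants. By
Fischer's inequality, each of these is at most the product of its diagonal
blocks, one for each layer. Thus
\[
\prod_i|\mathsf C_i|^2\le\prod_\Lambda G_\Lambda(\varrho_\Lambda),\qquad
G_\Lambda(\varrho)=\det\Bigl[\frac1{1-\varrho\hat z/\hat z'}\Bigr]_{z,z'\in\Lambda},
\qquad e^{-4\delta}\le\varrho_\Lambda\le e^{-2\delta/m}.
\]
Let $n=|\Lambda|$. By Cauchy's formula, $G_\Lambda(\varrho)$ equals
$\varrho^{n(n-1)/2}\exp(\sum_{k\ge1}\varrho^k|p_k(\Lambda)|^2/k)$ times a factor
independent of $\varrho$. Hence
\[
G_\Lambda(\varrho)=G_\Lambda(\sqrt\varrho)\,\varrho^{n(n-1)/4}
\exp\Bigl(-\sum_{k\ge1}\frac{\varrho^{k/2}-\varrho^k}k|p_k(\Lambda)|^2\Bigr).
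\]
For $\varrho=\varrho_\Lambda$ we have
$(\varrho^{k/2}-\varrho^k)/k\ge(\delta/m)e^{-4k\delta}$. Hadamard's inequality
for positive semidefinite matrices gives
$G_\Lambda(\sqrt\varrho)\le(1-\sqrt\varrho)^{-n}\le(C/\delta)^n$. It follows that
$\prod_i|\mathsf C_i|\le(C/\delta)^\ell e^{-\mathcal H/(4m)}$. Together with
\eqref{loss}, this proves the lemma.
\end{proof}

\begin{corollary}\label{conv}
The term of \eqref{D} indexed by $\vec\ell$ is at most $C^{\ell+1}/\ell!$ in
absolute value. The constant is uniform when the $\nu_{ij}$ have bounded total
variation and the $\zeta_i$ lie in a compact subset of $\C\setminus(-\infty,0]$.
\end{corollary}

\begin{proof}
By \eqref{gauss}, the $i$th theta ratio in \eqref{prod} is at most
$C^{\ell+1}e^{(\log|\Pi_i|)^2/\epsilon}$. So $|\mathcal I|\le C^{\ell+1}$ by
Lemma \ref{key}. Now use \eqref{sym} and
$\ell!/(\ell_1!\cdots\ell_m!)\le m^\ell$.
\end{proof}

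\subsection{Nested circles}
The second term of \eqref{nu} is needed because $g_x$ has an essential
singularity at $-1$. For suitable rational functions, it can be absorbed into
the choice of contours.

\begin{lemma}\label{nest}
Let $e^{-\delta}\le r_1^-<r_1^+<\dots<r_m^-<r_m^+\le e^\delta$. Suppose that each
$g_i$ is rational, with no poles in $r_i^+\le|z|\le e^\delta$ and no zeros in
$e^{-\delta}\le|z|\le r_i^-$. Then the term of \eqref{D} indexed by $\vec\ell$
equals
\begin{equation}\label{nested}
\frac{(-1)^\ell}{\ell_1!\cdots\ell_m!}\oint\cdots\oint\mathcal K\prod_i\mathsf C_i
\prod_aS_{\zeta_{[a]}}(w_a/v_a)\frac{g_{[a]}(w_a)}{g_{[a]}(v_a)}
\frac{dw_a}{2\pi\iota w_a}\frac{dv_a}{2\pi\iota v_a},
\end{equation}
where $|v_a|=r_{[a]}^-$, $|w_a|=r_{[a]}^+$ and
\[
\mathcal K=\exp\Bigl(-\sum_{i<j}\sum_{k\ge1}
\frac{\rho_{i,k}\,\rho_{j,-k}}{k(1-\tau^k)}\Bigr).
\]
\end{lemma}

\begin{proof}
Since $1/(k(1-\tau^k))=1/k+\beta_k$, Cauchy's formula gives
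\[
\mathcal K\prod_i\mathsf C_i=\det\Bigl[\frac1{1-v_b/w_a}\Bigr]_{a,b=1}^\ell
\prod_{[a]<[b]}\Xi(w_a,v_a;w_b,v_b).
\]
Expand the determinant over $\sigma$. For each $a$ in turn, move $w_a$ out to
radius $e^\delta$. It crosses $v_{\sigma a}$ exactly when $[a]<[\sigma a]$, and
the residue is the second term of \eqref{nu} on the circle of radius
$r^-_{[\sigma a]}$. In the remaining double integral, move $v_{\sigma a}$ in to
radius $e^{-\delta}$. Finally, move the radii $r_j^-$ of the residue terms to
$R_j$, simultaneously and preserving their order. Throughout,
$1<|w_a/v_a|<1/\tau$, so no other singularity is met.
\end{proof}

\subsection{Summation of the moments}

\begin{proposition}\label{rational}
Let $n_1\ge\dots\ge n_m\ge0$ be integers, and let $U_1\subset\dots\subset U_m$
be finite multisets of points inside $C_{-1}$. Put
$g_i(z)=(1+z)^{n_i}/\prod_{u\in U_i}(z-u)$ and $f_i(z)=g_i(z)/g_i(\tau z)$. Then
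\begin{equation}\label{sum}
\sum_{k_1,\dots,k_m\ge0}\ \prod_i\frac{(-\zeta_i)^{k_i}}{(\tau;\tau)_{k_i}}\,
M(\underbrace{f_1,\dots,f_1}_{k_1},\dots,\underbrace{f_m,\dots,f_m}_{k_m})
=\D(g_1,\dots,g_m;\vec\zeta\,)
\end{equation}
whenever $\zeta_i\notin(-\infty,0]$ and $|\zeta_i|(1+\max_{C_{-1}}|f_i|)<1$ for
all $i$.
\end{proposition}

\begin{proof}
For $|\lambda|\le1$, replace $g_i$ and $f_i$ by
\[
g_i^\lambda(z)=\frac{(1+\lambda z)^{n_i}}{\prod_{u\in U_i}(z-\lambda u)},\qquad
f_i^\lambda(z)=\frac{g_i^\lambda(\lambda z)}{g_i^\lambda(\tau\lambda z)}
=\Bigl(\frac{1+\lambda^2z}{1+\tau\lambda^2z}\Bigr)^{n_i}
\prod_{u\in U_i}\frac{\tau z-u}{z-u}.
\]
By \eqref{Mbound} and Corollary \ref{conv}, both sides of \eqref{sum} are then
holomorphic in $\lambda$ on the closed unit disc, and in $\vec\zeta$ on a
product of small slit discs. By analytic continuation, it suffices to match the
coefficients of each $\lambda^D$, for $\vec\zeta$ small depending on $D$.

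For small $\lambda$, write the right side as in Lemma \ref{nest}. The
coefficient of $\lambda^D$ in $\prod_ag^\lambda_{[a]}(w_a)/g^\lambda_{[a]}(v_a)$
is $P=P_0\prod_i\Pi_i^{|U_i|}$, where $P_0$ is a polynomial in the $\rho_{i,k}$
that does not depend on $\vec\ell$.

On the left side, fix $k_1,\dots,k_m$ and take $\lambda$ small. By Lemma
\ref{expand} with $j=1$ and a rescaling, $M$ becomes an integral over fixed
concentric circles with $|z_A|<\tau|z_{A+1}|$, with weights
$g_i^\lambda(z_A)/g_i^\lambda(\tau z_A)$. The coefficient of $\lambda^D$ in the
product of these weights is the same $P$, evaluated at the pairs
$(w,v)=(z_A,\tau z_A)$. At these pairs, $\mathcal K$ is the product of the
factors $\mathsf c(z_A,z_B)$ that join different groups.

On either side, the rest of the integrand is invariant under rotating all
variables of one group. So only the part of $P\mathcal K$ of degree zero in
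every group contributes. This part is a finite sum. Indeed, for each $i$, a
factor $\rho_{i',k}\rho_{j,-k}$ with $i'\le i<j$ adds $k$ to the total degree in
the first $i$ groups, no factor of $\mathcal K$ lowers that degree, and $P$
lowers it by at most $D$. Each monomial factorizes over the groups.

We are left with the case of one group, with a monomial $P$ in $\Pi$ and the
$\rho_k$ inserted on both sides. Apply Lemma \ref{strings} to the left side.
Along a string $w,\tau w,\dots,\tau^{s-1}w$, the pairs $(z,\tau z)$ telescope to
the single pair $(w,\tau^sw)$. The left side thus equals
\[
\sum_{\ell\ge0}\frac1{\ell!}\sum_{s_1,\dots,s_\ell\ge1}(-\zeta)^{\sum_as_a}
\oint\cdots\oint(P\,\mathsf C)\big|_{v_a=\tau^{s_a}w_a}
\prod_a\frac{dw_a}{2\pi\iota w_a}.
\]
For small $\zeta$ this converges absolutely, by Hadamard's inequality. If $h$ is
holomorphic in $0<|v|<|w|$ with at most a pole at $0$, then for small $\zeta$
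\[
\sum_{s\ge1}(-\zeta)^sh(\tau^sw)
=-\oint S_\zeta(w/v)\,h(v)\frac{dv}{2\pi\iota v},
\]
as one checks for $h(v)=v^n$. Applying this in each $v_a$ gives the right side.
\end{proof}

\subsection{Application to ASEP}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x^\pm=\max(\pm x,0)$ and $a_n=1-\gamma t/n$, and set
\begin{equation}\label{approx}
g_x^{(n)}(z)=\frac{(1+z)^{n-x^+}}{(z+a_n)^{n-x^-}\prod_b(z-u_b)}.
\end{equation}
For large $n$, Proposition \ref{rational} applies to
$g^{(n)}_{x_1},\dots,g^{(n)}_{x_m}$. As $n\to\infty$, $g_x^{(n)}/g_x\to1$ locally
uniformly away from $-1$. For $i<j$, the polynomial
$g^{(n)}_{x_i}/g^{(n)}_{x_j}$ tends to $(1+z)^{x_j-x_i}$. By \eqref{Mbound} and
Corollary \ref{conv}, we may pass to the limit in \eqref{sum}, for small
$\vec\zeta$ and uniformly in $u$.

Now integrate against $\omega_Y$. Proposition \ref{moments} and the identity
$\sum_ky^k/(\tau;\tau)_k=1/(y;\tau)_\infty$ give \eqref{maineq} for small
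$\vec\zeta$. Both sides are holomorphic on $(\C\setminus(-\infty,0])^m$, so they
agree there.
\end{proof}

The same approximation gives a reflection positivity property, needed in
Section \ref{sec5}. It is closely related to the Hall--Littlewood description
of the stochastic six-vertex model \cite{BBW}.

\begin{proposition}\label{rp}
Take step initial data and $t>0$. Put $H(x)=N_x(t)-x/2$ and
$\check H(x)=H(-x)$. Let $F$ be a finite real linear combination of functionals
$\prod_i1/(-\zeta_i\tau^{H(x_i)};\tau)_\infty$ with $x_i>0$ and $\zeta_i>0$.
Then $\E[F(\check H)F(H)]\ge0$.
\end{proposition}

\begin{proof}
Let $F_1,F_2$ be two of the products. By the preceding proof,
$\E[F_1(\check H)F_2(H)]$ is the limit of the series $\D$ formed with
\eqref{approx}. Write $a=a_n$. For each product, fix nested circles in
$\sqrt a<|z|<1$. Apply Lemma \ref{nest}, using the circles of $F_2$ for the
positive sites, and the images under $z\mapsto a/z$ of the circles of $F_1$ for
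the negative sites.

Let $\tilde g_x(z)=z^{n-x^-}g_x^{(n)}(z)$, so that
$\tilde g_{-x}(z)=1/\tilde g_x(a/z)$. We have
$y^{-j}S_\zeta(y)=S_{\zeta\tau^j}(y)$. After passing to $\tilde g$, a factor
with parameter $\zeta$ at either $x$ or $-x$ therefore carries the function
$S_{\zeta\tau^{n-|x|/2}}$.

In the groups at negative sites, substitute $(w,v)=(a/\tilde v,a/\tilde w)$, so
that $\rho_{i,k}=-a^k\tilde\rho_{i,-k}$. Their part of \eqref{nested} becomes the
integrand that $F_1$ has at positive sites. The part of $\mathcal K$ joining
the two sides becomes
\[
\exp\Bigl(\sum_{k\ge1}\frac{a^k}{k(1-\tau^k)}
\sum_i\tilde\rho_{i,-k}\sum_j\rho_{j,-k}\Bigr),
\]
whose expansion has positive coefficients. If we keep the terms with at most
$N$ pairs on each side, the series thus takes the form
$\sum_\mu b_\mu J_\mu(F_1)J_\mu(F_2)$ with $b_\mu>0$. The integrals $J_\mu$ are
real, by complex conjugation. This form is positive semidefinite, and it remains
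so as $N\to\infty$ and then $n\to\infty$.
\end{proof}

\section{Airy process asymptotics for ASEP}\label{sec4}

From here on the initial data is step.

\subsection{Scaling near the critical point}\label{scaling}
This subsection serves both limits. Write $\zeta_i=\tau^{-h_i}$ with $h_i$ real.
Let $\kappa\to0$, and suppose that
\begin{equation}\label{ABD}
\frac{\gamma t\kappa^3}{48}=A+O(\kappa),\qquad
\frac{x_i\kappa^2}8=B_i+O(\kappa),\qquad
\kappa\Bigl(h_i-\frac{\gamma t}4-\frac{x_i}2\Bigr)=D_i+O(\kappa),
\end{equation}
with $A>0$ and $B_1<\dots<B_m$. Take $\delta=d\kappa$, where $d$ is fixed and
$3Ad>\max_i|B_i|$, and assume $\delta\le d_m\min(\epsilon,1)$.

Substitute $w=e^{\kappa W}$ and $v=e^{\kappa V}$ with
$|\Im W|,|\Im V|\le\pi/\kappa$, and use these logarithms to define powers. In
\eqref{sym} we may replace $\mathcal I$ and $\nu_{ij}$ by
\[
\hat{\mathcal I}=\kappa^\ell\,\mathcal I\prod_i\Pi_i^{h_i},\qquad
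\hat\nu_{ij}=\frac{g_{x_j}(1)}{\kappa\,g_{x_i}(1)}\,w^{h_i}v^{-h_j}\,\nu_{ij},
\]
since the inserted factors cancel. Lemma \ref{key} and \eqref{gauss} give
\begin{equation}\label{Ihat}
|\hat{\mathcal I}|\le C^{\ell+1},
\end{equation}
where $C$ depends only on $m$, $d$ and an upper bound for $\epsilon$.

Let $\Psi_i(W)=AW^3-B_iW^2+D_iW$, and define $\nu_{ij}^\infty$ by
\[
\int h\,d\nu^\infty_{ij}=\iint h(W,V)\frac{e^{\Psi_i(W)-\Psi_j(V)}}{W-V}
\frac{dW\,dV}{(2\pi\iota)^2}
-\mathbf 1_{i<j}\int h(W,W)e^{\Psi_i(W)-\Psi_j(W)}\frac{dW}{2\pi\iota}.
\]
In the double integral $\Re W=d$ and $\Re V=-d$. In the single integral
$\Re W=d(2j-m-2)/m$.

\begin{lemma}\label{descent}
Both parts of $\hat\nu_{ij}$ have densities at most $Ce^{-c(|W|^2+|V|^2)}$. The
total variation of $\hat\nu_{ij}-\nu_{ij}^\infty$ is $O(\kappa)$.
\end{lemma}

\begin{proof}
We have $g_{x_i}(e^u)e^{h_iu}/g_{x_i}(1)=e^{\psi_i(u)}$, where
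\[
\psi_i(u)=\gamma t\Bigl(\frac u4-\frac12\tanh\frac u2\Bigr)
-x_i\log\cosh\frac u2+\Bigl(h_i-\frac{\gamma t}4-\frac{x_i}2\Bigr)u .
\]
For real $a$ and $|\phi|\le\pi$, a direct computation gives
\[
\Re\psi_i(a+\iota\phi)-\psi_i(a)
=-\frac{\gamma t}2\tanh\Bigl(\frac a2\Bigr)\Omega+\frac{x_i}2\log(1+\Omega),
\qquad\Omega=\frac{1-\cos\phi}{\cosh a+\cos\phi}.
\]
For $|a|\le d\kappa$ we have $\psi_i(a)=O(1)$ and
$\Omega\ge\log(1+\Omega)\ge c\phi^2$. At $a=\pm d\kappa$, the condition
$3Ad>|B_i|$ makes the first term dominate the second. This gives
$|e^{\psi_i(\kappa W)}|\le Ce^{-c|W|^2}$ for $\Re W=d$, and
$|e^{-\psi_j(\kappa V)}|\le Ce^{-c|V|^2}$ for $\Re V=-d$. In $\psi_i-\psi_j$ the
first term cancels, and $B_i<B_j$ gives the same decay for the single integral.

For $|W|\le1/\kappa$, Taylor's theorem gives
$|\psi_i(\kappa W)-\Psi_i(W)|\le C\kappa(1+|W|)^5$. Also, when
$2d/m\le\Re(W-V)\le2d$, both fractions below are bounded and
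\begin{equation}\label{entry}
\Bigl|\frac\kappa{1-v/w}-\frac1{W-V}\Bigr|\le C\kappa(1+|W|+|V|).
\end{equation}
The lemma follows from these bounds and the inequality
$|e^a-e^b|\le|a-b|\max(|e^a|,|e^b|)$.
\end{proof}

\subsection{Proof of Theorem \ref{airy}}
We may assume that $t$ is large. Use time $t/\gamma$ and
\[
\kappa=2^{4/3}t^{-1/3},\qquad h_i=\frac t4+\frac{x_i}2+\frac{\alpha_i^2-b_i}\kappa .
\]
Then \eqref{ABD} holds with $A=1/3$, $B_i=\alpha_i$ and $D_i=\alpha_i^2-b_i$.
All estimates below are uniform for bounded $b_i$. Write $N_i=N_{x_i}(t/\gamma)$.

\emph{Step 1: the series.} Let $\Sigma=1+\sum_a(|W_a|+|V_a|)$ and
$\Theta_i=\Pi_i^{h_i}\theta(-\Pi_i/\zeta_i)/\theta(-1/\zeta_i)$. Since
$|\rho_{i,\pm k}|\le ke^{k\delta}\kappa\Sigma$, we have
$|\mathcal E|\le C\kappa^2\Sigma^2$. By \eqref{gauss} and Cauchy--Schwarz,
\[
|\Theta_i-1|\le|\log\Pi_i|\;
\E\bigl[|\mathsf n+h_i|(1+|\Pi_i|^{\mathsf n+h_i})\bigr]
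\le C\kappa\Sigma\,e^{(\log|\Pi_i|)^2/\epsilon}.
\]
So \eqref{prod} and Lemma \ref{key} give
$|\hat{\mathcal I}-\kappa^\ell\prod_i\mathsf C_i|\le C^{\ell+1}\kappa\Sigma^2$.
Next replace the rows of the Cauchy determinants one at a time, using
\eqref{entry} and Hadamard's inequality. We find
\[
\Bigl|\hat{\mathcal I}-\prod_i\det\Bigl[\frac1{W_a-V_b}\Bigr]_{[a]=[b]=i}\Bigr|
\le C^{\ell+1}\ell^{\ell/2}\kappa\Sigma^2 .
\]
By Lemma \ref{descent}, replacing $\hat{\mathcal I}$ by this product of
determinants, and $\hat\nu$ by $\nu^\infty$, changes \eqref{sym} by at most
$\kappa C^{\ell+1}\ell^{\ell/2}/\ell!$. These errors sum to $O(\kappa)$.

\emph{Step 2: the limit.} Undo the antisymmetrization in the limiting series,
and write $1/(W_a-V_a)=\int_0^\infty e^{-\lambda(W_a-V_a)}d\lambda$. The series
becomes the expansion of $\det(I-K^\infty)$ on $L^2(\{1,\dots,m\}\times\R_+)$,
with $K^\infty(i,\lambda;j,\lambda')=\int e^{-\lambda W+\lambda'V}d\nu^\infty_{ij}$.
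Here $\Psi_i(W)=(W-\alpha_i)^3/3-b_iW$ up to a constant. Apply the Airy integral
to the double integral in $\nu^\infty_{ij}$, and Parseval's identity on a line
$\alpha_i<\Re W<\alpha_j$ to the single one. Up to conjugation, $K^\infty$
equals
\[
\Bigl(\int_0^\infty-\,\mathbf 1_{i<j}\int_{-\infty}^\infty\Bigr)
e^{-\mu(\alpha_i-\alpha_j)}\Ai(b_i+\lambda+\mu)\Ai(b_j+\lambda'+\mu)\,d\mu .
\]
This is the extended Airy kernel \cite{PrSp}. Hence
\begin{equation}\label{smooth}
\E\Bigl[\prod_i\frac1{(-\tau^{N_i-h_i};\tau)_\infty}\Bigr]
=\PP(\mathcal A(\alpha_i)\le b_i\ \forall i)+O(\kappa).
\end{equation}

\emph{Step 3: removing the smoothing.} The function
$y\mapsto1/(-\tau^y;\tau)_\infty$ is the distribution function of a random
variable $\chi$ with exponential tails. With independent copies $\chi_i$, the
left side of \eqref{smooth} is $\PP(N_i-\chi_i\ge h_i\ \forall i)$. Apply
\eqref{smooth} with one point, and use that $F_{\rm GUE}$ is Lipschitz. For
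$|h-h_i|\le2/\kappa$ we get
\[
\PP(h\le N_i<h+1)\,\PP(|\chi|\le1)\le\PP(h-1\le N_i-\chi_i<h+2)\le C\kappa .
\]
So $\PP(N_i\ge h_i\ \forall i)$ differs from the left side of \eqref{smooth} by
at most
\[
\sum_i\PP(|N_i-h_i|\le|\chi_i|)\le C\kappa\,\E[1+|\chi|]
+m\,\PP(|\chi|>1/\kappa)=O(\kappa).
\]
This proves the theorem. \qed

\section{The KPZ equation}\label{sec5}

We now prove Theorem \ref{kpz}. The weakly asymmetric limit gives
\eqref{kpzeq} when the points are close together. We then show that both sides
are analytic in each gap $X_{i+1}-X_i$.

We use two facts from \cite[Proposition 1.4 and Theorem 1.14]{ACQ}. First, the
continuous process $\Y$ is stationary. Second, with $t=T\gamma^{-4}$ and
$x=X\gamma^{-2}$,
\begin{equation}\label{acq}
\frac1{2\gamma}\,e^{(1-2\sqrt{pq})t}\,\tau^{N_x(t)-x/2}\longrightarrow Z(T,X)
\qquad(\gamma\to0)
\end{equation}
in law, for locally uniform convergence in $X$. By symmetry of the noise,
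$\check\Y=\Y(-\,\cdot\,)$ has the same law as $\Y$.

\subsection{The weakly asymmetric limit}\label{close}
Suppose that $\max_i|X_i|<d_mT$. Take $\kappa=\epsilon$, $\delta=d_m\epsilon$,
$x_i=\lfloor X_i\gamma^{-2}\rfloor$ and
\[
\zeta_i=\frac{1-\tau}{2\gamma}\,s_i\,\tau^{-x_i/2}
\exp\Bigl(\frac T{24}+\frac{X_i^2}{2T}+(1-2\sqrt{pq})t\Bigr).
\]
As $\tau\to1$, $1/(-(1-\tau)y;\tau)_\infty\to e^{-y}$ uniformly for $y\ge0$. So
by \eqref{acq}, the left side of \eqref{maineq} tends to that of \eqref{kpzeq}.

We have $\epsilon=2\gamma+\frac23\gamma^3+O(\gamma^5)$ and
$1-2\sqrt{pq}=\frac12\gamma^2+\frac18\gamma^4+O(\gamma^6)$. Hence \eqref{ABD}
holds with $A=T/6$, $B_i=X_i/2$ and $D_i=\log s_i+X_i^2/(2T)$. Up to a constant,
\[
\Psi_i(W)=\frac T6\Bigl(W-\frac{X_i}T\Bigr)^3+W\log s_i .
\]
By convergence of Riemann sums,
\[
\epsilon\,(v/w)^{h_i}S_{\zeta_i}(w/v)
=\epsilon\sum_n\frac{e^{\epsilon(n-h_i)(W-V)}}{1+e^{\epsilon(n-h_i)}}
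\longrightarrow\frac\pi{\sin\pi(W-V)} .
\]
Since $(\tau^y;\tau)_\infty(1-\tau)^{y-1}/(\tau;\tau)_\infty\to1/\Gamma(y)$,
\[
\Xi(w,v;w',v')\longrightarrow\Xi^\infty(W,V;W',V')
=\frac{\Gamma(1+V'-W)\,\Gamma(1+W'-V)}{\Gamma(1+W'-W)\,\Gamma(1+V'-V)} .
\]
By \eqref{Ihat} and Lemma \ref{descent}, dominated convergence applies both to
the integrals \eqref{sym} and to the sum over $\vec\ell$. The limit is
\eqref{D} with $S$, $\Xi$ and $\nu$ replaced by $\pi/\sin\pi(W-V)$, $\Xi^\infty$
and $\nu^\infty$.

Now repeat the proof of Lemma \ref{nest} with the vertical lines
$\Re V=X_i/T-d$ and $\Re W=X_i/T+d$, for small $d$, in place of the nested
circles. The lines can be moved as required there. Indeed, $e^{\Psi_i}$ has
Gaussian decay on vertical lines to the right of $X_i/T$, $e^{-\Psi_i}$ has it
to the left, and $e^{\Psi_i-\Psi_j}$ with $i<j$ has it on every vertical line.
All other factors grow at most exponentially.

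The result involves the full Cauchy determinant $\det[1/(W_a-V_b)]$. It is the
product of its diagonal blocks and of the factors
$\frac{(W_b-W_a)(V_b-V_a)}{(V_b-W_a)(W_b-V_a)}$ for $[a]<[b]$. These factors
remove the $1$'s from the Gamma functions in $\Xi^\infty$. Shifting group $i$ by
$X_i/T$ gives \eqref{kpzeq}. By Cauchy's theorem, its terms do not depend on
$d$ in the stated range.

Both sides of \eqref{kpzeq} depend only on the gaps, by stationarity of $\Y$.
So the identity holds whenever all gaps are sufficiently small.

\subsection{Analyticity of the series}
Take $\kappa=\epsilon$ and $\delta=d\epsilon$, with all $|w_a|=e^\delta$ and
$|v_a|=e^{-\delta}$. In the cross terms of $\hat{\mathcal I}$, multiply the
variables of group $i$ by $\lambda_i$. If all $|\lambda_i|=1$, this only rotates
the groups, so \eqref{Ihat} still holds. The cross terms are holomorphic in the
ratios $\lambda_i/\lambda_{i+1}$ on the closed unit polydisc. By the maximum
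principle, \eqref{Ihat} holds whenever $|\lambda_1|\le\dots\le|\lambda_m|$.

Choose $\lambda_i=e^{\epsilon X_i/T}$, where the $X_i$ are complex with
increasing real parts, and let $\epsilon\to0$. For $\Re W_a=d$ and $\Re V_a=-d$
we obtain
\[
\Bigl|\prod_i\det\Bigl[\frac\pi{\sin\pi(W_a-V_b)}\Bigr]_{[a]=[b]=i}
\prod_{[a]<[b]}\Xi^\infty(W_a,V_a;W_b+\Delta_{ab},V_b+\Delta_{ab})\Bigr|
\le C^{\ell+1}.
\]
Antisymmetrize the integrand of \eqref{kpzeq} in the $V_a$ of each group. It
becomes $1/\prod_i\ell_i!$ times the product of the expression just bounded, the
determinant $\det[1/(W_a-V_b-\Delta_{ab})]_{a,b=1}^\ell$, and weights with
Gaussian decay. That determinant is at most $C^\ell\ell!$, locally uniformly on
the set where $\Re(X_{i+1}-X_i)>2dT$ for all $i$. The terms of \eqref{kpzeq} are
therefore at most $C^{\ell+1}/\ell!$ there. As $d$ may be taken small, the
series converges absolutely for all positive gaps and is real-analytic in them.

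\subsection{Analyticity of the Laplace transform}
We use the argument, familiar from Euclidean field theory \cite{OS}, that
reflection positivity implies analyticity. Let $\mathcal V$ be the real span of
the functionals $\exp(-\sum_is_i\Y(X_i))$ with $s_i>0$ and $X_i>0$. By
Proposition \ref{rp} and \eqref{acq}, $\E[F(\check\Y)F(\Y)]\ge0$ for all
$F\in\mathcal V$. For $F,G\in\mathcal V$ and $b>0$, set
\[
\varphi_{F,G}(b)=\E\bigl[F(\check\Y)\,G(\Y(b+\cdot\,))\bigr].
\]
This is continuous in $b$. It is symmetric in $F$ and $G$, by stationarity and
reflection invariance. Apply the positivity to the functional
$\sum_jc_jF(\Y(b_j+\cdot\,))$, which lies in $\mathcal V$. By stationarity,
\[
\sum_{j,k}c_jc_k\,\varphi_{F,F}(b_j+b_k)\ge0\qquad(c_j\in\R,\ b_j>0).
\]
A continuous function on $(0,\infty)$ with this property is the two-sided
Laplace transform of a positive measure, by the Bernstein--Widder theorem
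\cite[Chapter VI]{Wid}. In particular it is real-analytic. By polarization,
every $\varphi_{F,G}$ is real-analytic.

Take $F$ to describe the points $X_1,\dots,X_i$ and $G$ the points
$X_{i+1},\dots,X_m$, each translated so that its nearest point is arbitrarily
close to the origin. This shows that the left side of \eqref{kpzeq} is
real-analytic in $X_{i+1}-X_i\in(0,\infty)$, for any fixed values of the other
gaps. The same is true of the right side, and by Section \ref{close} the two
agree when all gaps are small. Enlarging the gaps one at a time completes the
proof of Theorem \ref{kpz}. \qed

\appendix
\section{Combinatorics}\label{app}

\subsection{Theta function identities}
Kronecker's case of Ramanujan's ${}_1\psi_1$ sum states that
\[
S_\zeta(w/v)=\frac{(\tau;\tau)_\infty^2\,\theta(-v/(\zeta w))}
{\theta(-1/\zeta)\,\theta(v/w)}.
\]
Frobenius' determinant \cite{Fro} is
\[
\det\Bigl[\frac{\theta(ax_iy_j)}{\theta(a)\theta(x_iy_j)}\Bigr]
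=\frac{\theta(a\prod_ix_iy_i)}{\theta(a)}\,
\frac{\prod_{i<j}x_jy_j\,\theta(x_i/x_j)\,\theta(y_i/y_j)}{\prod_{i,j}\theta(x_iy_j)}.
\]
Write $\theta(y)=(1-y)(\tau y;\tau)_\infty(\tau/y;\tau)_\infty$ and collect the
linear factors into a Cauchy determinant. With $\Pi=\prod_av_a/w_a$, this gives
\begin{equation}\label{frob}
\det[S_\zeta(w_a/v_b)]=\frac{\theta(-\Pi/\zeta)}{\theta(-1/\zeta)}\,
\det\Bigl[\frac1{1-v_b/w_a}\Bigr]\prod_{a,b}\Xi(w_a,v_a;w_b,v_b).
\end{equation}

By the Jacobi triple product, $\theta(-y)$ is a positive multiple of
$\sum_n\tau^{n(n-1)/2}y^n$. Let $\zeta=\tau^{-h}$ with $h$ real, and let
$\mathsf n$ be an integer random variable with weights proportional to
$e^{-\epsilon(n+h-1/2)^2/2}$. Then
\begin{equation}\label{gauss}
\Pi^h\,\frac{\theta(-\Pi/\zeta)}{\theta(-1/\zeta)}=\E[\Pi^{\mathsf n+h}],\qquad
\E[e^{b(\mathsf n+h)}]\le Ce^{b^2/(2\epsilon)}\quad(b\le0).
\end{equation}
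The bound follows by completing the square. Here $C$ is the ratio of the maximum
to the minimum of $y\mapsto\sum_ne^{-\epsilon(n+y)^2/2}$, which stays bounded
when $\epsilon$ is bounded above. For complex $\zeta$, the inequality
$|\theta(-y)|\le\theta(-|y|)$ reduces the bound to that for $|\zeta|$, at the
cost of a factor $\theta(-1/|\zeta|)/|\theta(-1/\zeta)|$.

\subsection{Expansion in strings}
The next lemma is the version of \cite[Proposition 3.2.1]{BC} and
\cite[Proposition 5.2]{BCS} for concentric circles. We include a short proof.

\begin{lemma}\label{strings}
Let $P$ be a symmetric Laurent polynomial in $k$ variables. Write $w\circ s$ for
the concatenation of the strings $w_a,\tau w_a,\dots,\tau^{s_a-1}w_a$. With
circles $|z_A|<\tau|z_{A+1}|$ and $|w_a|=1$,
\begin{multline*}
\frac1{(\tau;\tau)_k}\oint\cdots\oint P(z)\prod_{A<B}\mathsf c(z_A,z_B)
\prod_A\frac{dz_A}{2\pi\iota z_A}\\
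=\sum_\ell\frac1{\ell!}\sum_{\substack{s_1+\dots+s_\ell=k\\ s_a\ge1}}
\oint\cdots\oint P(w\circ s)\det\Bigl[\frac1{w_b-\tau^{s_a}w_a}\Bigr]
\prod_a\frac{dw_a}{2\pi\iota}.
\end{multline*}
\end{lemma}

\begin{proof}
By polarization we may take $P=\prod_Af(z_A)$, with $f=\sum_jf_jz^j$ a Laurent
polynomial. Multiply by $y^k$, where $y$ is a formal variable, and sum over $k$.
Let $(\mathsf Ah)(w)=f(w)h(\tau w)$. In the basis $w^n$, $n\in\Z$, the operator
$\mathsf A$ gives weight $f_{n'-n}\tau^n$ to a step from $n$ to $n'$. Let
$\mathsf P_+$ and $\mathsf P_-$ be the projections onto $n\ge0$ and $n<0$.

The right side is the expansion of
$\det(I+\sum_{s\ge1}y^s\mathsf A^s\mathsf P_+)$. This is the principal minor of
$(I-y\mathsf A)^{-1}$ on $n\ge0$. On a finite window of $\Z$, Jacobi's identity
for complementary minors turns it into
$\det(I-y\mathsf A\mathsf P_-)/\det(I-y\mathsf A)$. Let the window grow. The
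coefficient of $y^k/k$ in the logarithm of the right side is then the total
weight of the closed $k$-step walks that visit $\Z_{\ge0}$.

The integral on the left is a polynomial in $1/\tau$, so we may compute it for
$\tau>1$. There all circles can be taken to be the unit circle. By
\cite[Lemma B.2]{BCS}, the sum of $\prod_{A<B}\mathsf c(z_A,z_B)$ over
permutations of the variables is
$(\tau;\tau)_k\,z_1\cdots z_k\det[1/(z_A-\tau z_B)]$. The generating function
of the left side is therefore $\det(I-y\mathsf A\mathsf P_-)$. The coefficient
of $y^k/k$ in its logarithm is minus the total weight of the closed $k$-step
walks that avoid $\Z_{\ge0}$.

Up to translation there are finitely many closed $k$-step walks of nonzero
weight. Translation by $n$ multiplies the weight by $\tau^{kn}$. The sums
$\sum_{n\ge n_0}\tau^{kn}$ for $\tau<1$ and $-\sum_{n<n_0}\tau^{kn}$ for
$\tau>1$ are the same rational function of $\tau$. Hence the two sides agree.
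\end{proof}

\end{document}
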